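\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\PVI{{\rm P_{VI}}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}

\title{Algebraic differential equations without movable singularities\\ and their linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider algebraic ordinary differential equations, of any order and any degree, whose general solution has no movable singularity, not even a pole. We prove that this solution always obeys a linear equation whose coefficients are given by a system of strictly lower order with the Painlev\'e property. The relation between the sixth Painlev\'e equation and its tau function is therefore the general rule. As a consequence, a complete polynomial vector field on $\C^n$ is, for every $n$, a linear system over a rational flow of smaller dimension. The proof combines value distribution theory, a local uniformization theorem for derivations valid in all dimensions, and Mori's construction of rational curves.
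\end{abstract}

\noindent\textit{Keywords}: Painlev\'e property; tau function; complete vector field; valued differential field; rational curves.

\section{Introduction}

Painlev\'e \cite{Painleve} presented the functions defined by his equations in two ways: as solutions with movable poles, and as quotients of functions with no movable singularity at all. For the sixth equation $\PVI$, with solution $u(x)$, the second way leads to the tau function,
\begin{equation}
\tau'=h(x,u,u')\,\tau .
\label{eqtau}
\end{equation}
Here $h$ is rational, and its movable singularities are simple poles of residue one \cite{Okamoto,Conte}. One such $h$ also governs the mean curvature of Bonnet surfaces, from whose moving frame Conte \cite{Conte} derives a Lax pair of $\PVI$.

Elimination of $u$ yields a nonlinear third order ordinary differential equation (ODE) for $\tau$, whose general solution is holomorphic outside the fixed singularities. Two older examples of such an ODE arise from
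\begin{align}
& y'=hy,\qquad {h''}^2=-4{h'}^3+g_2h'-g_3, && y=a\,e^{bx}\sigma(x-c),\label{eqsigma}\\
& y''=hy,\qquad h'=1, && y=a\,{\rm Ai}(x+c)+b\,{\rm Bi}(x+c).\label{eqAiry}
\end{align}
In all three cases the nonlinear equation conceals a linear one, whose coefficients obey an equation of lower order.

One may ask whether this is forced. Among the new functions sought in Painlev\'e's programme, the simplest would be those without any movable singularity. Can an ODE of high order define such a function in a way which is not of the above kind?

At order one, the theory of Fuchs and Poincar\'e says no \cite[Chap.~XIII]{Ince}. At order two and degree one, the question can be examined on the list of Painlev\'e and Gambier \cite{Painleve,Gambier}. In the autonomous polynomial case, it is the problem of describing complete polynomial vector fields. Brunella \cite{Brunella} solved that problem on $\C^2$, using the work of McQuillan on foliations. Guillot and Rebelo \cite{GR} and Guillot \cite{Guillot} then treated vector fields with single-valued solutions on arbitrary projective surfaces. In higher dimension we know only of partial results, such as \cite{RR}. One obstacle is that the proofs on surfaces start from a reduction of the singularities of the vector field, which to our knowledge is available only up to dimension three \cite{CRS,MP}.

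We obtain the following.
\begin{enumerate}
\item In every order and every degree, a general solution without movable singularities obeys a linear equation over a system of lower order, and this system has the Painlev\'e property (Theorem \ref{thmain}).
\item Every complete polynomial vector field on $\C^n$, or on any affine variety, is a linear system over a rational flow of smaller dimension. On $\C^3$ it is integrated by linear equations and elliptic functions (Corollary \ref{corfields}).
\item A derivation can be made regular along any valuation of the kind that general solutions produce, whatever the dimension (Proposition \ref{propunif}). This replaces the reduction of singularities.
\end{enumerate}

Section \ref{secstatement} gives the definitions and the theorem. In section \ref{secvalues}, the growth of the general solution with respect to its initial values is converted into a measure on absolute values. Section \ref{secbound} deduces a bound on pluricanonical forms, and section \ref{seclinear} turns this bound into rational curves and then into the linear equation. Consequences are drawn in section \ref{seccons}. The uniformization theorem is proved in the Appendix.

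\section{Equations without movable singularities}
\label{secstatement}

Let $\Delta\subset\C$ be a disk and $K$ a field of meromorphic functions on $\Delta$, stable under ${\rm d}/{\rm d}x$. A \textit{system of order $n\ge1$} is a finitely generated extension $L$ of $K$ of transcendence degree $n$, in which $K$ is algebraically closed, together with a derivation $\delta$ extending ${\rm d}/{\rm d}x$. An ODE
\begin{equation}
P(x,y,y',\dots,y^{(n)})=0,
\label{eqODE}
\end{equation}
with $P$ an absolutely irreducible polynomial with coefficients in $K$, defines the system $L=K(y,\dots,y^{(n)})$. A rational vector field on a complex variety defines a system with $K=\C$.

Let $X$ be a smooth projective model of $L$ over $K$. Its coefficients are functions of $x$, so it defines a family of varieties $X_x$. On the total space, $\delta$ is a meromorphic vector field, whose integral curves are the solutions.

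We call $y\in L$ \textit{holomorphic} if there is a dense Zariski open set $V\subset X$ with the following property. For all $x_0\in\Delta$ outside a countable set, and all initial points in $V_{x_0}$, the value of $y$ on the solution continues holomorphically to $\Delta$. For (\ref{eqODE}) this says that the general solution has no movable singularity. Fixed singularities are avoided by the choice of $\Delta$, and nothing is required of singular solutions.

\begin{theorem}
\label{thmain}
Let $(L,\delta)$ be a system of order $n$, generated as a differential field over $K$ by holomorphic elements $y_1,\dots,y_s$. There is a differential field $M$, with $K\subset M\subset L$ and $M$ algebraically closed in $L$, such that:
\begin{enumerate}
\item[(i)] the transcendence degree of $M$ over $K$ is less than $n$;
\item[(ii)] each $y=y_i$ obeys a linear equation
\begin{equation}
\delta^ry+a_1\delta^{r-1}y+\dots+a_ry=0,\qquad a_j\in M;
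\label{eqlinear}
\end{equation}
\item[(iii)] $M$ has the Painlev\'e property, in the sense that its elements are meromorphic in $\Delta$ on a general solution. When $r$ is minimal, all solutions of the resulting equation (\ref{eqlinear}) are holomorphic in $\Delta$.
\end{enumerate}
\end{theorem}

By (iii), the movable poles of the $a_j$ are apparent singularities. Conversely, a linear equation with property (iii) obviously has a general solution without movable singularities.

\textit{Remark}. One cannot always take $M=K$, nor $r=1$, as (\ref{eqtau})--(\ref{eqAiry}) show. The solutions are not assumed to have finite order of growth.

Only finitely many elements of $K$ enter the data. For the proof of (i) and (ii), we may therefore replace $K$ by the differential field which they generate over $\Q$, and assume that $K$ is countable. Set
\[
W_N={\rm span}_K\{1,\ \delta^ly_i:\ l\le N,\ 1\le i\le s\},\qquad W=\bigcup_N W_N .
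\]
We have to find $M$ such that $MW$ has finite dimension over $M$. If $W$ has finite dimension over $K$, then $M=K$ will do. \textit{From now on, $W$ has infinite dimension.}

\section{From the general solution to a family of absolute values}
\label{secvalues}

The estimates of this section are of the usual Nevanlinna type. Recording their limit as a measure on absolute values follows the point of view of globally valued fields \cite{GVF}.

\textbf{First step. A family of solutions.}
Shrink $V$ so that it is affine and $\delta$ and the $y_i$ are regular on it. All elements of $W$ are then regular on $V$. Since $W$ has infinite dimension, the orders of the poles of the $\delta^ly_i$ are unbounded along some component $E$ of $X\setminus V$.

Choose $x_0$ outside a countable set, so that this remains true on $X_{x_0}$. Near a general point of $E_{x_0}$, take coordinates $p=(p_1,\dots,p_n)$, valid around the closed unit polydisk, in which the complement of $V_{x_0}$ is $\{p_1=0\}$. To lighten the notation, let $x_0=0$ and let $\Delta$ contain the closed unit disk.

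Evaluate the elements of $L$ on the solution with initial point $p$. By Hartogs' lemma, the $y_i$ become holomorphic functions of $(p,x)$ for $p_1\ne0$, $|x|\le1$. We thus identify $L$ with a field of meromorphic functions of $(p,x)$, and $\delta$ with $\partial/\partial x$.

Put $\partial_j=\partial/\partial p_j$, and let $\cF$ be the countable field generated by $L$ and the $\partial_jL$. The flow is locally invertible near $x=0$, so the $n$ derivations $\partial_j:L\to\cF$ are linearly independent over $\cF$. The Taylor coefficients of $y_i$ at $x=0$ are meromorphic across $p_1=0$. Hence so is the leading Laurent coefficient in $x$ of any element of $\cF$.

For an integer $\rho\ge2$ and for $t\le1$, put
\[
q=\bigl(2(\rho p_1-1),p_2,\dots,p_n\bigr),\qquad B_t=\{|q|<t,\ |x|<t\},
\]
\[
U=\log\max(1,|y_1|,\dots,|y_s|),\qquad T_\rho(t)=\int_{B_t}U .
\]
Integrals are taken for the Lebesgue measure in $(q,x)$, and all constants are independent of $\rho$. The submean inequality and Cauchy's inequality give
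\[
\sup_{|q|<1/4}\log|\delta^ly_i(q,0)|\le C\,T_\rho(1/2)+C_l ,
\]
with $C$ independent of $l$. If $\delta^ly_i$ has a pole of order $e$ along $E$, the left side is at least $e\log\rho-C_l'$. Therefore
\begin{equation}
T_\rho(1/2)/\log\rho\longrightarrow\infty .
\label{eqgrowth}
\end{equation}

For large $\rho$ there is $t\in[1/2,3/4]$ with $T_\rho(t+1/T_\rho(t))\le2T_\rho(t)$. Otherwise the iteration $t\mapsto t+1/T_\rho(t)$, started at $1/2$, would stay below $3/4$ while $T_\rho$ doubles at each step. Fix such a $t$, and write $B=B_t$, $T=T_\rho(t)$.

\textbf{Second step. Three estimates.}
Call $f\in\cF$ \textit{regular} if its poles lie in hyperplanes $x={\rm const}$.

\begin{lemma}
\label{lemest}
As $\rho\to\infty$:
\begin{enumerate}
\item[(a)] $\int_{B_{t'}}\log|f|\ge-C_f\log\rho$ for regular $f\ne0$ and $1/2\le t'\le1$;
\item[(b)] $\int_B\log^+|Df/f|=o(T)$ for $f\in L^*$ and $D=\delta,\partial_1,\dots,\partial_n$;
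\item[(c)] $\int_B\bigl|\log|f|\bigr|=O(T)$ for $f\in\cF^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Multiplying $f$ by a rational function of $x$ changes the integral by $O(1)$. We may thus assume that $f$ is holomorphic and that $f(p,0)\not\equiv0$. Then $f(p,0)=p_1^{\,e}f_1(p)$, with $f_1$ holomorphic and not identically zero on $p_1=0$. The integral of $\log|f_1|$ over $|q|<t'$ is bounded below, and the submean inequality in $x$ gives (a).

(b) It suffices to treat a polynomial $f$ in the $\delta^ly_i$ with holomorphic coefficients. Put $\eps=1/(3T)$. The submean inequality gives $U\le CT^{2n+3}$ on $B_{t+2\eps}$. By Cauchy's inequality, $\log|f|\le CT^{2n+3}$ on $B_{t+\eps}$. Together with (a), this bounds the $L^1$ norm of $\log|f|$ on $B_{t+\eps}$ by $CT^{2n+3}$.

For a subharmonic function $v$ one has $\int_{B_t}|\nabla v|\le C\eps^{-1}\int_{B_{t+\eps}}|v|$. Take $v=\log|f|$. By the concavity of the logarithm, $\int_B\log^+|\nabla v|=O(\log T)$. Passing from $q_1$ to $p_1$ adds $O(\log\rho)$, which is $o(T)$ by (\ref{eqgrowth}).

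(c) By (b), $\int_B\log^+|f|=O(T)$ for $f=\delta^ly_i$ and $f=\partial_j\delta^ly_i$. The same then holds for any polynomial in these functions over $K$. Such polynomials are regular, so (a) gives (c) for them, and hence for their quotients.
\end{proof}

\textbf{Third step. Passage to the limit.}

\begin{proposition}
\label{propmeasure}
There is a finite measure $\mu$ on a set of real ultrametric absolute values $\nu$ of $\cF$, trivial on $K$. Each function $\nu\mapsto\log|f|_\nu$, $f\in\cF^*$, is bounded and measurable, and
\begin{align}
&|\delta f|_\nu\le|f|_\nu,\qquad|\partial_jf|_\nu\le|f|_\nu &&(f\in L),\label{eqbounded}\\
&\int U(\nu)\,{\rm d}\mu=1, && U(\nu)=\log\max(1,|y_1|_\nu,\dots,|y_s|_\nu),\label{eqmass}\\
&\int\log|f|_\nu\,{\rm d}\mu\ge0 &&(f\ne0\hbox{ regular}).\label{eqJensen}
\end{align}
\end{proposition}

\begin{proof}
Enumerate $\cF^*=\{f_1,f_2,\dots\}$. Choose $C_i>0$ with $\int_B|\log|f_i||\le C_iT$ for all large $\rho$, and put
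\[
G=\sum_i2^{-i}C_i^{-1}\bigl|\log|f_i|\bigr|,\qquad\hbox{so that}\qquad\int_BG\le T .
\]
The functions $\log|f_i|/G$ map $B$, up to a null set, into the compact space $\prod_i[-2^iC_i,2^iC_i]$. Push forward the measure of density $G/T$, and let $\mu$ be a weak limit along a subsequence. Denote the $i$-th coordinate of a point $\nu$ by $\log|f_i|_\nu$.

Let $\varphi$ be a continuous function of finitely many coordinates, positively homogeneous of degree one. Then
\[
\int\varphi(\log|f_i|_\nu)\,{\rm d}\mu=\lim\frac1T\int_B\varphi(\log|f_i|).
\]
This gives (\ref{eqmass}), and (\ref{eqJensen}) by Lemma \ref{lemest}(a). The limit vanishes for each of the nonnegative functions
\[
\bigl|\log|fg|-\log|f|-\log|g|\bigr|,\qquad\log^+\frac{|f+g|}{\max(|f|,|g|)},\qquad\bigl|\log|c|\bigr|,\qquad\log^+\frac{|Df|}{|f|},
\]
where $c\in K^*$ and the last one is as in Lemma \ref{lemest}(b). There are countably many such functions. Hence almost every $\nu$ is an ultrametric absolute value, trivial on $K$ and obeying (\ref{eqbounded}).
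\end{proof}

\section{A bound on pluricanonical forms}
\label{secbound}

We first state the uniformization theorem. Let $k$ be an algebraically closed differential field of characteristic zero. Let $\Lambda$ be an algebraically closed extension of finite transcendence degree, with a nontrivial real ultrametric absolute value which is trivial on $k$. For an algebraically closed field $H$ between $k$ and $\Lambda$, let $\cO_H$ be its valuation ring, and put
\[
[f]_H=\inf_{h\in H}|f-h|\qquad(f\in\Lambda).
\]

A \textit{chart} of $H$ is a local ring $A\subset\cO_H$, dominated by $\cO_H$, which is the strict henselization of $k[\zeta_1,\dots,\zeta_e]$ at the prime ideal $(\zeta_1,\dots,\zeta_a)$. Here $\zeta$ is a transcendence basis of $H$ over $k$, and $a\ge1$. Thus $A$ is regular, the ${\rm d}\zeta_i$ form a basis of its differentials over $k$, and $|\zeta_1|<1$.

\begin{proposition}
\label{propunif}
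Let $\delta$ be a derivation of $\Lambda$ extending that of $k$. Assume that $|\delta f|\le|f|$ for all $f\in\Lambda$, and that $[f]_H>0$ for every $H$ as above and every $f\notin H$. Then every finite subset of $\cO_\Lambda$ lies in a chart of $\Lambda$ stable under $\delta$.
\end{proposition}

This applies to each $\nu$ of Proposition \ref{propmeasure} with $U(\nu)>0$, taking $k=\overline K$ and $\Lambda=\overline L$. Indeed, extend $\nu$ to $\overline\cF$. The bounds (\ref{eqbounded}) persist on $\overline L$, by (\ref{eqextend}) below. Let $f\notin H$. Since the $\partial_j$ are independent, some combination $\xi=\sum b_j\partial_j$, with $b_j\in\overline\cF$, kills $H$ and has $\xi f=1$. Then $1\le|f-h|\max|b_j|$ for all $h\in H$, so $[f]_H>0$.

Choose $N_0$ such that $W_{N_0}$ generates the field $L$. For $N\ge N_0$, let $X_N$ be a smooth projective model of $L$ on which $W_N$ generates an invertible sheaf $H_N$. This sheaf is nef and big. Let $\cK_N$ be the canonical class of $X_N$.

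A section of $m\cK_N+lH_N$, with $m\ge1$ and $l\ge0$, is a rational $m$-canonical form $\omega$ which near every point of $X_N$ reads
\begin{equation}
\omega=a\,f^l\,({\rm d}u_1\wedge\dots\wedge{\rm d}u_n)^m,\qquad f\in W_N,\quad a,u_1,\dots,u_n\hbox{ in the local ring}.
\label{eqomega}
\end{equation}

\begin{proposition}
\label{propbound}
There is $\gamma>0$, independent of $N$, such that $m\cK_N+lH_N$ has a nonzero section only if $l\ge\gamma m$.
\end{proposition}

\begin{proof}
As in the method of Carlson and Griffiths \cite{CG}, we pull $\omega\ne0$ back by the flow. The function
\[
F_\omega=a\,f^l\det(\partial_ju_i)^m\in\cF^*
\]
does not depend on the expression (\ref{eqomega}). We estimate it in three ways.

First, let $Z$ be an irreducible hypersurface in the space of $(p,x)$, $p_1\ne0$, other than a hyperplane $x={\rm const}$. The order along $Z$ is a valuation trivial on $K$. Its ring contains $W$ and is stable under the $\partial_j$. Using (\ref{eqomega}) at its centre on $X_N$, we see that $F_\omega$ has no pole along $Z$. So $F_\omega$ is regular, and (\ref{eqJensen}) applies to it.

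Second, use (\ref{eqomega}) at the centre of an absolute value $\nu$. By (\ref{eqbounded}) we have $|\partial_ju_i|_\nu\le1$ and $\log|f|_\nu\le U(\nu)$. Hence
\begin{equation}
\log|F_\omega|_\nu\le l\,U(\nu).
\label{eqweak}
\end{equation}

Third, assume $U(\nu)>0$, and let $y_*$ be one of the $y_i$ of largest absolute value. By Proposition \ref{propunif}, there is a $\delta$-stable chart $A$ of $\overline L$ containing $1/y_*$, $\delta y_*/y_*$ and all the $y_i/y_*$. The module $y_*A$ is stable under $\delta$ and contains $1$ and the $y_i$. Therefore
\[
W\subset y_*A .
\]
The point is that a single chart serves for all $N$. Write $\omega=b\,y_*^{\,l}({\rm d}\zeta_1\wedge\dots\wedge{\rm d}\zeta_n)^m$. For a prime $\mathfrak p$ of $A$ of height one, use (\ref{eqomega}) at the centre of $A_{\mathfrak p}$ on $X_N$. This shows that $b\in A_{\mathfrak p}$. Since $A$ is normal, $b\in A$. Moreover $|\partial_j\zeta_i|_\nu\le|\zeta_i|_\nu\le1$, so
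\begin{equation}
\log|F_\omega|_\nu\le l\,U(\nu)+m\log|\zeta_1|_\nu,\qquad|\zeta_1|_\nu<1,
\label{eqstrong}
\end{equation}
where $\zeta_1$ depends on $\nu$ but not on $N,m,l,\omega$.

Now let $c(\nu)$ be the infimum of $1$ and of all the numbers $(l\,U(\nu)-\log|F_\omega|_\nu)/m$. There are countably many $(N,m,l,\omega)$, so $c$ is measurable. It is nonnegative by (\ref{eqweak}), and positive where $U>0$ by (\ref{eqstrong}). By (\ref{eqmass}), $\gamma=\int c\,{\rm d}\mu$ is positive. Finally,
\[
0\le\int\log|F_\omega|_\nu\,{\rm d}\mu\le l-\gamma m .\qedhere
\]
\end{proof}

\section{From rational curves to the linear equation}
\label{seclinear}

Varieties are now taken over $\overline K$, which may be embedded in $\C$. We use three published results.

\begin{enumerate}
\item On a smooth projective variety, a divisor which is not pseudoeffective has negative degree on the curves of some covering family (Boucksom, Demailly, P\u aun and Peternell \cite{BDPP}).
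\item Let $\Gamma$ be a curve on a smooth projective variety of dimension $n$ with canonical class $\cK$. Let $\cK\cdot\Gamma<0$, and let $H$ be nef. Then through every point of $\Gamma$ there passes a rational curve $C$ with $H\cdot C\le2n\,(H\cdot\Gamma)/(-\cK\cdot\Gamma)$ (Miyaoka and Mori \cite{MM}).
\item Let $\cD$ be a filtered $\Q$-algebra whose graded ring is commutative and noetherian, and let $I$ be a left ideal. Then the radical of ${\rm gr}\,I$ is closed under the Poisson bracket (Gabber \cite{Gabber}).
\end{enumerate}

\textbf{First step. Curves on which $W$ has finite dimension.}
Since $H_N$ is big, Proposition \ref{propbound} implies that $\cK_N+\frac\gamma2H_N$ is not pseudoeffective. By the first two results, a general point of $X_N$ lies on a rational curve $C$ with
\[
H_N\cdot C\le d,\qquad d=\lfloor4n/\gamma\rfloor .
\]
The restrictions of the elements of $W_N$ to $C$ therefore span a space of dimension at most $d+1$.

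Let $\overline X$ be the birational image of $X$ under the linear system $W_{N_0}$, and shrink $V$ so that it is an open subset of $\overline X$. The images of the above curves in $\overline X$ have degree at most $d$. Integral curves of degree at most $d$ in $\overline X$ which meet $V$ are parametrized by a scheme of finite type. In it, those on which $W_N$ spans a space of dimension at most $d+1$ form a closed subset $Z_N$.

The sequence $Z_N$ decreases, so it is stationary. For each $N$, the curves of $Z_N$ cover a dense subset of $\overline X$. Hence there is an irreducible covering family of curves on which the whole of $W$ spans a space of dimension at most $d+1$.

Cut the parameter space down to dimension $n-1$, keeping the family covering. The function field of the total space is then a finite extension of $L\overline K$. Differentiation along the curves defines a nonzero $K$-derivation $\xi$ of $\overline L$. Over the constants of $\xi$, the span of $W$ has finite dimension. The Wronskian of a basis gives an operator such that
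\begin{equation}
(\xi^e+b_1\xi^{e-1}+\dots+b_e)\,W=0,\qquad b_j\in\overline L .
\label{eqxi}
\end{equation}
The conjugates of $\xi$ under ${\rm Gal}(\overline L/L)$ have the same property.

\textbf{Second step. The field $M$.}
Let $\cH$ be the smallest $\overline L$-space of $K$-derivations of $\overline L$ which contains these conjugates and is closed under brackets and under $[\delta,\cdot\,]$. Let $\cD$ be the ring of differential operators generated by $\overline L$ and $\cH$. Its graded ring is the symmetric algebra of $\cH$. Let $I\subset\cD$ be the left ideal of operators which kill $W$, and let $J$ be the radical of ${\rm gr}\,I$.

Since $\delta W\subset W$, the ideal $I$ is stable under $[\delta,\cdot\,]$. In characteristic zero the radical of a differential ideal is differential, so $J$ is stable too. By Gabber's theorem, $J\cap\cH$ is closed under brackets. By (\ref{eqxi}), it contains the conjugates of $\xi$. Hence $J\cap\cH=\cH$, and $\cD/I$ has finite dimension over $\overline L$.

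Let $\widetilde M$ be the field of common constants of $\cH$. It is algebraically closed, and it differs from $\overline L$ because $\xi\ne0$. It is stable under the Galois group and under $\delta$. The solutions of $I$ in $\overline L$ are the homomorphisms of $\cD$-modules $\cD/I\to\overline L$, so their dimension over $\widetilde M$ is at most that of $\cD/I$ over $\overline L$. Thus $\widetilde MW$ has a finite basis over $\widetilde M$, which can be chosen in $W$.

The coordinates of an element of $W$ in this basis are Galois invariant. They therefore belong to
\[
M=\widetilde M\cap L .
\]
So $MW$ has finite dimension over $M$, which proves (i) and (ii) of Theorem \ref{thmain}.

\textbf{Third step. The singularities are apparent.}
Every element of $M$ is a rational function of the $\delta^ly_i$, so it is meromorphic in $\Delta$ on a general solution.

If $r$ is minimal in (\ref{eqlinear}), then $y,\dots,\delta^{r-1}y$ are linearly independent over $M$. They remain linearly independent over $\C$ on a general fibre of the map from $V_{x_0}$ to a model of $M$. The solutions issued from this fibre give holomorphic functions $y$ which all obey the same equation (\ref{eqlinear}). Their initial vectors span $\C^r$, so they span all its solutions. This proves (iii) and completes the proof of Theorem \ref{thmain}.\qed

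\section{Irreducible equations and complete vector fields}
\label{seccons}

A candidate for a new function of order $n$ should neither contain a subsystem of lower order nor be linearizable. Such a candidate cannot avoid movable singularities, whichever dependent variable is chosen.

\begin{corollary}
Assume that no differential field between $K$ and $L$ has transcendence degree strictly between $0$ and $n$, and that no element of $L\setminus K$ obeys a linear equation over $K$. Then no element of $L\setminus K$ is holomorphic. In particular, if all movable singularities are poles, every $f\in L\setminus K$ has movable poles and movable zeros.
\end{corollary}

\begin{proof}
If $f$ were holomorphic, we could apply Theorem \ref{thmain} to the differential field generated by $f$. The first assumption forces $M=K$, and this contradicts the second. The same applies to $1/f$.
\end{proof}

\begin{corollary}
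\label{corfields}
Let $v$ be a complete algebraic vector field on an irreducible affine variety $V$ of dimension $n\ge1$, for instance a complete polynomial vector field on $\C^n$. There is a dominant rational map $\pi:V\dashrightarrow S$, with $\dim S<n$, such that:
\begin{enumerate}
\item[(a)] $v$ projects to a rational vector field on $S$ whose general solution is meromorphic in $\C$;
\item[(b)] some vector $Y$ of regular functions on $V$, which includes the affine coordinates, obeys $v(Y)=(\mathcal A\circ\pi)\,Y$, where $\mathcal A$ is a matrix of rational functions on $S$.
\end{enumerate}
For $V=\C^3$, the flow is obtained by algebraic operations, by solving linear equations, and by composing elliptic functions with quadratures.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thmain} to the affine coordinates, with $K=\C$. Take for $S$ a smooth projective model of $M$, and for $\mathcal A$ the companion matrix of the equations (\ref{eqlinear}).

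For $V=\C^3$, the variety $S$ is a point, a rational curve or a rational surface. If the field on $S$ is holomorphic, it generates a subgroup of a linear algebraic group and is integrated by linear equations. On a curve this is always the case, since a pole would produce branch points.

On a surface with a Zariski dense single-valued solution, the Main Theorem of \cite{Guillot} (see also \cite{GR}) gives two possibilities, up to a birational map. Either the field is holomorphic, or it preserves a rational or elliptic fibration and has its poles in fibres. If no solution is Zariski dense, there is a rational first integral, and the field is holomorphic on its general level curves. In the last two cases, the flow on $S$ is given by two successive first order equations with fixed critical points. These reduce to Riccati or Weierstrass equations, or are integrated algebraically \cite[Chap.~XIII]{Ince}.
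\end{proof}

\section{Conclusion}

The absence of movable singularities always comes from a linear equation over a system of lower order with the Painlev\'e property. In the search for new functions, such equations therefore add only linear steps, of which the tau function of $\PVI$ is the model.

Two questions are left open. The first is the classification of the systems $M$ themselves, that is, Painlev\'e's problem in high order when poles are allowed. The second concerns polynomial vector fields. The Weierstrass function does occur in the base for (\ref{eqsigma}), but that equation is not a polynomial vector field. We do not know whether every complete polynomial vector field can be integrated by linear equations alone.

\appendix
\renewcommand{\thesection}{\Alph{section}}
\section{Uniformization of a derivation along an absolute value}

This Appendix proves Proposition \ref{propunif}. We build a tower of subfields, each of which is almost stable under $\delta$, and then construct the chart by descending the tower. Without a derivation, the scheme is that of local uniformization \cite{Zariski,KK}. Lemma \ref{lemKap} is a version in several variables of results of Kaplansky \cite{Kaplansky}. For valued differential fields with $|\delta f|\le|f|$, see \cite{ADH}.

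We use a standard fact about residue characteristic zero \cite[Chap.~5]{EP}. The algebraic closure of a valued field is obtained from its strict henselization by adjoining radicals, and each finite step has an orthogonal basis of radicals. In particular, the henselization is algebraically closed if the value group is divisible and the residue field algebraically closed.

Let $D$ be a derivation of the algebraic closure $\overline F$ of a valued field $F$, with values in an ultrametric seminormed space over $\overline F$. Then
\begin{equation}
\|Df\|\le\kappa|f|\ \hbox{ on }F\quad\Longrightarrow\quad\|Df\|\le\kappa|f|\ \hbox{ on }\overline F .
\label{eqextend}
\end{equation}
For the strict henselization, this holds because its valuation ring is a union of \'etale algebras. For radicals, it follows from $D(f^{1/N})/f^{1/N}=Df/(Nf)$.

All derivations below restrict on $k$ to a multiple of the given derivation of $k$. We write $\|D\|=\sup|Df|/|f|$.

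\subsection{The monomial subfield}

Choose $z_1,\dots,z_a\in\Lambda$ such that the $\log|z_i|$ form a basis over $\Q$ of $\log|\Lambda^*|$. Choose units $s_1,\dots,s_b$ whose residues form a transcendence basis of the residue field over $k$. Let $H_0$ be the algebraic closure of $k(z,s)$. It has the same value group and residue field as $\Lambda$. Therefore
\begin{equation}
[f]_H<|f|\qquad(f\ne0,\ H\supset H_0).
\label{eqimmediate}
\end{equation}

Let $\theta_i$ denote the following derivations of $H_0$: the $z_i\partial/\partial z_i$, the $\partial/\partial s_j$, and the extension of the derivation of $k$ which kills $z$ and $s$. The absolute value is monomial on $k(z,s)$, so $\|\theta_i\|\le1$. Any derivation $D:H_0\to\Lambda$ with $\|D\|\le1$ can be written
\begin{equation}
D=\sum e_i\theta_i,\qquad|e_i|\le1 .
\label{eqtheta}
\end{equation}

\begin{lemma}
\label{lembase}
Every finite subset of $\cO_{H_0}$ lies in a chart of $H_0$ stable under the $\theta_i$.
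\end{lemma}

\begin{proof}
The subset lies in the strict henselization of the valuation ring of $k(s)(z^{1/N})$, for some $N$. By Perron's algorithm \cite{Zariski}, that valuation ring is the directed union of the rings $k(s)[w]_{(w)}$. Here $w_1,\dots,w_a$ runs over the bases of the group of monomials in $z^{1/N}$ such that $|w_i|<1$. These rings are stable under the $\theta_i$, and so are their strict henselizations.
\end{proof}

\subsection{Orthogonal families}

Let $H\supset H_0$ be algebraically closed. Call $t=(t_1,\dots,t_d)$ \textit{orthogonal of radius $r>0$} over $H$ if
\[
\Bigl[\sum h_it_i\Bigr]_H=r\max|h_i|\qquad(h_i\in H).
\]
Choose $c^\ell\in H^d$ and $\eps_\ell\in H$ such that $|t_i-c_i^\ell|<|\eps_\ell|$ and $|\eps_\ell|$ decreases strictly to $r$. Put $\tau^\ell=(t-c^\ell)/\eps_\ell$, and let $H'$ be the algebraic closure of $H(t)$.

\begin{lemma}
\label{lemKap}
The $t_i$ are algebraically independent over $H$. Let $R_\ell\subset\cO_{H'}$ be the henselization of $\cO_H[\tau^\ell]$ at the centre of the absolute value. For $f\in H'$, $f\ne0$, put $\|{\rm d}f\|=\max|\partial f/\partial t_i|$. Then $[f]_H=r\|{\rm d}f\|$, and for all large $\ell$:
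\begin{enumerate}
\item[(a)] $f$ is the product of an element of $H$ and a unit of $R_\ell$;
\item[(b)] $f\in H+\lambda R_\ell$, with $\lambda\in H$ and $|\lambda|=[f]_H|\eps_\ell|/r$.
\end{enumerate}
Moreover, for each $\eta>1$, every finite dimensional $H$-subspace of $H'/H$ has a basis $f_i$ such that $\max|h_i|[f_i]_H\le\eta\,[\sum h_if_i]_H$ for all $h_i\in H$.
\end{lemma}

\begin{proof}
Fix $\ell_0$. For $\ell>\ell_0$, the components of $\tau^{\ell_0}$ are affine functions of $\tau^\ell$. Their coefficients are bounded by some $\theta<1$ independent of $\ell$. In particular the rings $R_\ell$ increase.

We first treat polynomials $f$, by induction on the degree. We read (a) as saying that the constant term of the expansion of $f$ in $\tau^\ell$ strictly dominates the other coefficients. Let $f$ be nonconstant, and let (a) hold at $\ell_0$ for its nonzero partial derivatives. For $\ell>\ell_0$, each $\partial f/\partial t_i$ is then a constant $h_i$ plus a polynomial in $\tau^\ell$ with coefficients bounded by $\theta\|{\rm d}f\|$, and $\max|h_i|=\|{\rm d}f\|$. Nonzero integers have absolute value one, so integration gives
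\begin{equation}
f=h_0+\sum h_i(t_i-c_i^\ell)+g,
\label{eqTaylor}
\end{equation}
where the coefficients of $g$ are bounded by $\theta|\eps_\ell|\,\|{\rm d}f\|$. For large $\ell$ this bound is less than $r\|{\rm d}f\|$. Orthogonality then gives $[f]_H=r\|{\rm d}f\|>0$. Hence $f(t)\ne0$, and (b) holds. By (\ref{eqimmediate}), $|\eps_\ell|\,\|{\rm d}f\|<|f|$ for large $\ell$, which gives (a).

It follows that the union of the $R_\ell$ contains the valuation ring of $H(t)$. This union is henselian, so it equals $\cO_{H'}$. Thus (a) holds for every nonzero $f\in H'$.

The argument leading to (\ref{eqTaylor}) now applies to any $f\in H'$, by expanding the elements of $R_\ell$ in $\cO_H[[\tau^\ell]]$. We need only know that an element of $R_\ell$ whose coefficients are all divisible by $\lambda$ lies in $\lambda R_\ell$. Such an element comes from the henselization of $A_0[\tau^\ell]$, for some noetherian henselian local subring $A_0$ of $\cO_H$. By Krull's intersection theorem, it lies in the ideal generated by its coefficients, as required.

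Finally, the argument for polynomials holds equally over the completion $\widehat H$. So $t$ is algebraically independent over $\widehat H$, and $H'$ and $\widehat H$ are linearly disjoint over $H$. On a finite dimensional subspace of $H'/H$, the norm $[\,\cdot\,]_H$ therefore remains a norm after extension of scalars to $\widehat H$. Over a complete field, bases with the stated property exist. They can be approximated by bases defined over $H$.
\end{proof}

\subsection{A tower of almost stable subfields}

Say that $H$ is \textit{almost stable} under a derivation $D$ if, for some $\kappa<1$,
\begin{equation}
[Dh]_H\le\kappa|h|\qquad(h\in H).
\label{eqalmost}
\end{equation}

\begin{lemma}
\label{lemtower}
There is a chain $H_0\subset H_1\subset\dots\subset H_N=\Lambda$ of fields, each almost stable under $\delta$, such that $H_{j+1}$ is the algebraic closure of $H_j(t)$ for some orthogonal family $t$ over $H_j$.
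\end{lemma}

\begin{proof}
The field $H_0$ is almost stable by (\ref{eqtheta}) and (\ref{eqimmediate}), with $\kappa=\max[e_i]_{H_0}$.

Let $H\ne\Lambda$ satisfy (\ref{eqalmost}) for $\delta$. Take $t_1\notin H$. By hypothesis, $r=[t_1]_H$ is positive. After subtracting an element of $H$, we may assume that $\kappa|t_1|<r$. Put $t_{i+1}=\delta t_i$, so that $|t_i|\le|t_1|$.

We have $[t_i]_H\le r$ for all $i$. Indeed, if $t_i=h+g$ with $h\in H$ and $|g|\le r'$, where $r<r'\le|t_1|$, then $[\delta t_i]_H\le\max(\kappa|t_1|,r')$.

Let $d$ be maximal such that $t=(t_1,\dots,t_d)$ is orthogonal of radius $r$. It is finite by Lemma \ref{lemKap}. By maximality, $[t_{d+1}-\sum_{i\le d}h_it_i]_H<r$ for some $h_i\in H$. Hence $[t_{d+1}]_{H'}<r$.

Let $f=\sum f_\alpha(t-c^\ell)^\alpha$ be a polynomial over $H$. Take $\ell$ so large that $|f_\alpha|\,|\eps_\ell|^{|\alpha|}\le|f|$ and $|c^\ell_i|\le|t_1|$. Then
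\[
\delta f=\sum_\alpha(\delta f_\alpha)(t-c^\ell)^\alpha+\sum_{i\le d}\frac{\partial f}{\partial t_i}\,(t_{i+1}-\delta c_i^\ell),
\qquad\Bigl|\frac{\partial f}{\partial t_i}\Bigr|\le\frac{|f|}r .
\]
Therefore $[\delta f]_{H'}\le\kappa'|f|$, where
\[
\kappa'=\max\bigl(\kappa|t_1|,\ [t_{d+1}]_{H'}\bigr)/r<1 .
\]
The bound extends to rational functions by the Leibniz rule, and to $H'$ by (\ref{eqextend}). So $H'$ is almost stable. The process stops because the transcendence degree is finite.
\end{proof}

\subsection{Construction of the chart}

Call a derivation $D:H_j\to H_j$ \textit{admissible} if $\|D\|\le1$ and every $H_i$, $i<j$, is almost stable under $D$. Thus $\delta$ is admissible on $H_N$. Any derivation of $H_j$ with $\|D\|<1$ is admissible. Proposition \ref{propunif} is the case $j=N$ of the following statement, which we prove by induction on $j$.

\medskip
\textit{Given finitely many admissible derivations of $H_j$ and finitely many elements of $\cO_{H_j}$, there is a chart of $H_j$ which is stable under the former and contains the latter.}
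\medskip

For $j=0$, apply Lemma \ref{lembase} to the given elements together with the coefficients $e_i$ of (\ref{eqtheta}).

Now let $H=H_j$ and $H'=H_{j+1}$, with the notation of Lemma \ref{lemKap}. Let $D$ be admissible on $H'$, with constant $\kappa$ in (\ref{eqalmost}). Choose $\eta>1$ with $\eta^2\kappa<1$.

\textit{The action of $D$ on $H$.}
The $H$-span of $D(H)$ has finite dimension, because $H$ has finite transcendence degree. Choose a basis $f_i$ of its image in $H'/H$ as in Lemma \ref{lemKap}, and write
\[
Dh=\widetilde Dh+\sum_i(D_ih)f_i\qquad(h\in H).
\]
Then $\widetilde D$ and the $D_i$ are derivations of $H$, and $\|D_i\|\,[f_i]_H\le\eta\kappa$. For large $\ell$, Lemma \ref{lemKap}(b) gives $f_i\in H+\lambda_ia_i$, with $a_i\in R_\ell$ and $|\lambda_i|\le\eta[f_i]_H$. Hence
\begin{equation}
D|_H=D_0+\sum_ia_i\,(\lambda_iD_i),\qquad\|\lambda_iD_i\|\le\eta^2\kappa<1,
\label{eqdecomp}
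\end{equation}
where $D_0$ is a derivation of $H$. The $\lambda_iD_i$ are admissible. So is $D_0$, because it differs from $D|_H$ by a map of norm less than one.

\textit{The action of $D$ on $\tau^\ell$.}
Fix $\ell_0$ with $\eta^2\kappa|\eps_{\ell_0}|\le r$. Fix an index $i$, and put $\beta=D(t_i-c_i^{\ell_0})$. For $\ell>\ell_0$,
\[
\beta=D(t_i-c_i^\ell)+D(c_i^\ell-c_i^{\ell_0}),\qquad\hbox{so}\qquad[\beta]_H\le\max(|\eps_\ell|,\kappa|\eps_{\ell_0}|).
\]
Letting $\ell\to\infty$ gives $[\beta]_H\le r$. By Lemma \ref{lemKap}(b), $\beta\in H+\eps_\ell R_\ell$ for large $\ell$. By (\ref{eqdecomp}) and the choice of $\ell_0$, also $D(c_i^\ell-c_i^{\ell_0})\in H+\eps_\ell R_\ell$.

Thus $D(t_i-c_i^\ell)\in H+\eps_\ell R_\ell$. Its absolute value is at most $|\eps_\ell|$, so it lies in $\eps_\ell R_\ell$. By (\ref{eqdecomp}) again, $D\eps_\ell/\eps_\ell\in R_\ell$. Therefore
\[
D\tau_i^\ell\in R_\ell .
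\]

\textit{End of the induction.}
Choose one $\ell$ which is large enough for all the given derivations, and such that $R_\ell$ contains the given elements. These elements, the $a_i$ and the $D\tau^\ell_i$ form a finite subset of $R_\ell$. This subset lies in the henselization $A$ of $A_0[\tau^\ell]$ as soon as the chart $A_0$ of $H$ contains a suitable finite subset of $\cO_H$.

By the induction hypothesis, we may choose such an $A_0$ stable under all the derivations $D_0$ and $\lambda_iD_i$. Then $A$ is a chart of $H'$, and each given $D$ maps $A_0[\tau^\ell]$ into $A$. Since $A$ is a union of \'etale algebras over $A_0[\tau^\ell]$, it is stable under $D$. This completes the induction and the proof of Proposition \ref{propunif}.\qed

\end{document}
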